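# Box Crossing and Hyperscaling for Critical Continuum Percolation in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Gilbert (Poisson Boolean) model in $\mathbb R^3$ at its critical intensity. We prove that the probability of crossing a box of any fixed shape stays bounded away from $0$ and $1$ at all scales, and that the number of crossing clusters has an exponential tail. This is a three-dimensional counterpart of the Russo–Seymour–Welsh theorem. We also prove hyperscaling and quasi-multiplicativity up to constants, together with power bounds on the one-arm probability that rule out mean-field behavior. Nothing is assumed about critical exponents. The proof combines continuum versions of inequalities of Feng and Gladkov with rotation invariance and with a resampling argument showing that critical crossings cannot be straight.

## 1 Introduction

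### 1.1 The model

Let $\eta$ be a Poisson process of intensity $\lambda$ on $\mathbb R^3$, and join two of its points when their distance is at most $1$. This is Gilbert's graph [7], the random connection model with connection function $\mathbf 1_{\{|x|\le1\}}$. Let $\lambda_c$ be its critical intensity. Unless stated otherwise, $\lambda=\lambda_c$.

Write $B(x,r)$ for the closed ball and $B_r=B(0,r)$. For $D\subseteq\mathbb R^3$ put
$$Z(D)=\bigcup_{x\in\eta\cap D}B(x,\tfrac12),\qquad Z=Z(\mathbb R^3).$$
For compact sets $A,A'$, we write $A\leftrightarrow A'$ *in* $D$ if some component of $Z(D)$ meets both. We omit $D$ when $D=\mathbb R^3$. Define
$$\pi(t)=\mathbb P(0\leftrightarrow\partial B_t),\qquad \pi(s,t)=\mathbb P(B_s\leftrightarrow\partial B_t),\qquad \tau(|x|)=\mathbb P(0\leftrightarrow x).$$
By the FKG inequality, $\tau$ is comparable to the two-point function used in [11]. Let $|\mathscr C|$ be the volume of the component of $Z$ containing the origin.

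### 1.2 Main results

**Theorem 1.1 (Box crossing).** *For every $\rho\ge1$ there is $c(\rho)>0$ such that the following holds for all $r\ge1$. Let $\mathcal R$ be a rectangular box with side lengths in $[r,\rho r]$. Fix two opposite faces, and let $N$ be the number of components of $Z\cap\mathcal R$ that meet both. Then*
$$\mathbb P(N\ge1)\ge c(\rho),\qquad \mathbb P(N\ge k)\le(1-c(\rho))^k\quad(k\ge1).$$

Thus a long thin box is crossed lengthwise with uniformly positive probability. With uniformly positive probability, the vacant set separates the two large faces of a flat box.

**Theorem 1.2 (Hyperscaling).** *Uniformly in $1\le s\le t$,*
$$\tau(t)\asymp\pi(t)^2,\qquad \pi(s,t)\asymp\frac{\pi(t)}{\pi(s)},\qquad \mathbb P\big(|\mathscr C|\ge t^3\pi(t)\big)\asymp\pi(t).\tag{1.1}$$
*Moreover, there are $\varepsilon,c,C>0$ such that*
$$c\,(s/t)^{1-\varepsilon}\le\pi(s,t)\le C\,(s/t)^{\varepsilon}.\tag{1.2}$$

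In particular, there is no percolation at $\lambda_c$. The triangle diagram restricted to $B_t$ is at least $ct^{6\varepsilon}$, and $\mathbb P(|\mathscr C|\ge v)\ge cv^{-(1-\varepsilon)/(2+\varepsilon)}$ for $v\ge1$. So the triangle condition and the mean-field volume tail $v^{-1/2}$ both fail by a power.

### 1.3 Literature overview and discussion

Heydenreich, van der Hofstad, Last and Matzke [11] proved mean-field behavior for the random connection model in high dimensions, and for spread-out versions when $d>6$. Below six dimensions one expects instead a bounded number of large clusters at each scale; see Aizenman [1]. Borgs, Chayes, Kesten and Spencer [5] derived hyperscaling on $\mathbb Z^d$ from the postulate that critical crossing probabilities stay away from $1$.

In the plane, crossing bounds are due to Russo [20] and Seymour and Welsh [21]. See Alexander [3] for the Boolean model and Kesten [13] for the resulting scaling relations. Crossing bounds are also known in slabs [18], and Hutchcroft [12] proved hyperscaling for a class of long-range models.

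Dimension three became accessible only recently. Kozma and Nitzan [14] reduced the absence of critical percolation on $\mathbb Z^d$ to an inequality on finite graphs, which was proved in 2026 [16, 19]. Feng [6] then obtained polynomial one-arm decay for bond percolation by comparing a cluster with a fixed path. He reports independent work of Demin along similar lines.

Closest to this paper is the preprint of Guo, Li and Zeng [10]. It states the analogue of (1.1) for bond percolation on $\mathbb Z^3$, and its proof relies on an annulus estimate from a companion paper listed there as in preparation. We use neither paper. We give a complete proof, including the annulus bounds and crossings of boxes of every shape, for a model to which the inequalities for bond percolation do not directly apply.

Our argument uses that a curve is just large enough to be hit by a critical cluster in $\mathbb R^3$. It does not cover dimensions four and five, and we do not treat other connection functions.

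### 1.4 Overview, discussion of proof, and notation

Section 3 extends Feng's path inequality [6] and Gladkov's three-point inequality [8] to the Boolean model. Both need additional arguments, because one ball can merge many clusters. Lemma 3.2 follows Feng's proof closely.

Together, these inequalities give hyperscaling at scales where $t\pi(t)$ has been growing. Section 4 shows this with only polynomial loss in the growth rate, using rotation invariance.

The central difficulty is the borderline case $\pi(t)\approx1/t$. Section 5 shows that $n$ dyadic scales without growth force $\pi(s,t)\le n^{20}s/t$ on those scales. Critical crossings are then almost straight, by a count of boxes with two disjoint arms; such a count also appears in [22]. Aizenman and Burchard [2] deduce roughness from annulus bounds, but their gain is too small when the prefactor is $n^{20}$. Section 7 obtains a constant gain every $O(\log n)$ scales, which gives a contradiction.

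The main theorems are deduced in Section 6. The renormalization there is in the spirit of [9, 14, 6].

Constants $c,C$ are positive and absolute unless stated otherwise, and $r_0$ is a large absolute constant. Curves are polygonal. Paths are self-avoiding paths in Gilbert's graph. We write
$$\tau^D(x,y)=\mathbb P(x\leftrightarrow y\text{ in }D),\qquad \tau_R(|x|)=\tau^{B_R}(0,x),\qquad\tau_\infty=\tau.$$

## 2 Preliminaries

### 2.1 Standard tools

We use the FKG and BK inequalities for Poisson processes [11, Section 2.3; 15]. We also use that the one-arm probability decays exponentially when $\lambda<\lambda_c$ [17], and that the mean cluster size is infinite at $\lambda_c$ [11, Section 1.3]. Independence in disjoint regions gives
$$\tau(t)\le C\pi(t/3)^2\quad(t>0),\qquad \pi(t)\le\pi(s-2)\pi(s,t)\quad(2<s\le t).\tag{2.1}$$

Suppose a curve $\gamma$ meets both boundary spheres of a shell $\{\rho\le|x-y|\le\rho+s\}$. Its *radial measure* $\mu$ is the law of the first point of $\gamma$ whose distance from $y$ equals a uniform random number in $[\rho,\rho+s]$. For decreasing $F\ge0$,
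$$\iint F(|x-x'|)\,\mu(dx)\mu(dx')\le\frac2s\int_0^sF(t)\,dt.\tag{2.2}$$

### 2.2 Domains and cells

A *domain* is a compact union $D$ of unit balls in which any two points at distance at most $5$ are joined by a curve of length at most $10$. We only need large balls, large spherical shells, and neighborhoods of segments.

The *cells* of $D$ are the Voronoi cells in $D$ of a maximal $\frac18$-separated subset. They have diameter at most $\frac14$ and volume at least $c$. An occupied cell is covered by $Z(D)$, and Poisson points in equal or touching cells are adjacent. Two cells within distance $4$ are joined by a chain of at most $C$ touching cells.

### 2.3 A lower bound at criticality

The following is a version of the Hammersley–Simon–Lieb bound.

**Lemma 2.1.** *If $s\ge r_0$ and $|y|=t\ge10s$, then $\mathbb P(B_s\leftrightarrow B(y,s)\text{ in }B_{2t})\ge c(s/t)^2$.*

*Proof.* Cover $\partial B_t$ by $k\le C(t/s)^2$ balls of radius $s/2$ centered on it. Split a long path from $B_s$ after its first vertex of norm at least $t$. For one of the centers $y'$, the first part realizes the event of the lemma, and the second part starts in $B(y',s)$.

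The probability $p$ of that event does not depend on $y'$. By BK and iteration, $\pi(s,(j+2)t)\le(kp)^j$. Exponential decay is impossible at $\lambda_c$, so $kp\ge1$. ∎

## 3 Two connection inequalities

Throughout this section, all connections are in a fixed domain $D$.

### 3.1 Comparison with a fixed curve

Let $\gamma^+$ denote the closed $2$-neighborhood of $\gamma$.

**Proposition 3.1.** *There is $a\in(0,1]$ such that the following holds for $\lambda\in[\lambda_c/2,\lambda_c]$. For compact sets $O,A$ there is a random curve $\Gamma$ from $O$ to $A$ such that, for every compact $T\subseteq D$,*
$$\mathbb P(O\leftrightarrow A,\ O\not\leftrightarrow T)\le\mathbb P(O\leftrightarrow A)\,\mathbb E_\Gamma\big[\mathbb P(O\cup\Gamma^+\not\leftrightarrow T)^a\big].\tag{3.1}$$
*The inner probability is computed with the curve held fixed. Consequently,*
$$\mathbb P(O\leftrightarrow T)\ge a\,\mathbb P(O\leftrightarrow A)\,\mathbb E_\Gamma\big[\mathbb P(\Gamma^+\leftrightarrow T)\big].\tag{3.2}$$

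We first prove a finite statement. Consider a finite hypergraph whose hyperedges are open independently, with probabilities less than $1$. An open hyperedge joins all its nodes, and isolated nodes count as clusters. Fix a node set $\Sigma$, and let $b_R$ be the number of clusters that meet $\Sigma$ but not $R$.

**Lemma 3.2.** *Suppose that, in every configuration, every hyperedge meets at most $\Delta$ clusters that intersect $\Sigma$. Put $K=2^{\Delta+1}$. Then, for all node sets $A,T$,*
$$\frac{\mathbb E[2^{b_A};\,T\not\leftrightarrow\Sigma]}{\mathbb E[2^{b_A}]}\le\mathbb P(T\not\leftrightarrow\Sigma)^{1/K}.$$

*Proof.* Put $R=A\cup T$, and let $\hat{\mathbb P}$ have density proportional to $2^{b_R}$. We have $b_A\ge b_R$, with equality on $\{T\not\leftrightarrow\Sigma\}$. It therefore suffices to show that $m:=\hat{\mathbb P}(T\not\leftrightarrow\Sigma)$ satisfies $m^K\le\mathbb P(T\not\leftrightarrow\Sigma)$.

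*Step 1: a correlation inequality.* Under $\hat{\mathbb P}$, color each of the $b_R$ clusters blue independently with probability $\frac12$. Let $\mathcal B$ be the blue set. We claim that, for any node set $e$,
$$\hat{\mathbb P}(e\cap\mathcal B\ne\varnothing,\ T\not\leftrightarrow\Sigma)\ge\hat{\mathbb P}(e\cap\mathcal B\ne\varnothing)\,m.\tag{3.3}$$
Add two nodes $\mathsf r,\mathsf b$, and join each to each node of $\Sigma$ independently with probability $z$. Condition the product measure on $\mathsf b\not\leftrightarrow R\cup\{\mathsf r\}$. The cluster $\mathcal B_z$ of $\mathsf b$ is then positively associated, by the argument of van den Berg, Häggström and Kahn [4].

Indeed, resample alternately the cluster of $R\cup\{\mathsf r\}$ and that of $\mathsf b$, each time using fresh hyperedges disjoint from the other cluster. This chain preserves the conditional law. It converges to that law, since the state $\{\mathsf b\}$ can be reached from every state in one round. After any number of rounds, the cluster of $\mathsf b$ is increasing in the bits used for it and decreasing in the others. Harris' inequality gives positive association.

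The conditional probability of $\{T\not\leftrightarrow\Sigma\}$ given $\mathcal B_z$ is increasing in $\mathcal B_z$. So (3.3) holds in the extended model.

An original cluster with $k\ge1$ nodes of $\Sigma$ receives weight $(1-z)^k$ if it meets $R$, and $2(1-z)^k-(1-z)^{2k}$ otherwise. As $z\uparrow1$, the configuration and $\mathcal B_z\setminus\{\mathsf b\}$ therefore converge in law to $\hat{\mathbb P}$ and $\mathcal B$. This proves (3.3).

*Step 2: induction on the number of hyperedges.* The assertion is trivial if $T$ meets $\Sigma$ or meets no hyperedge. Otherwise let $e$ be a hyperedge meeting $T$, open with probability $p$.

In the hypergraph without $e$, let $m_0,m_1$ be the values of $m$ for $T$ and for $T\cup e$. In that hypergraph, put
$$u=\hat{\mathbb P}(e\leftrightarrow\Sigma\mid T\not\leftrightarrow\Sigma),\qquad v=\hat{\mathbb P}(e\cap\mathcal B\ne\varnothing).$$
Opening $e$ amounts to replacing $T$ by $T\cup e$. This multiplies the numerator of $m_0$ by $1-u$ and its denominator by $1-v$. Hence
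$$m=m_0h(p),\qquad m_1=m_0h(1),\qquad h(p)=\frac{1-pu}{1-pv}.$$
By (3.3) and the definition of $\Delta$, we have $v\le(1-2^{-\Delta})u$. Therefore
$$(h^K)''=\frac{Kh^{K-2}(u-v)}{(1-pv)^4}\big[(K-1)(u-v)-2v(1-pu)\big]\ge0.$$
So $m^K\le(1-p)m_0^K+pm_1^K\le\mathbb P(T\not\leftrightarrow\Sigma)$, by the induction hypothesis. ∎

*Proof of Proposition 3.1.* *Step 1: choice of the curve.* Form a graph $\mathcal G$ on the cells and two further vertices $\mathsf o,\mathsf a$. Join two cells if they contain adjacent Poisson points. Join a cell to $\mathsf o$ (respectively $\mathsf a$) if one of its balls meets $O$ (respectively $A$).

On $\{O\leftrightarrow A\}$, choose uniformly an edge set $F$ of $\mathcal G$ whose vertices of odd degree are exactly $\mathsf o$ and $\math s\!\!\phantom{a}\mathsf a$. There are $2^{\mathrm{cyc}(\mathcal G)}$ choices, where $\mathrm{cyc}$ is the dimension of the cycle space.

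Let $V$ be the component of $\mathsf o$ in $F$ after deleting $\mathsf a$, and let $F_V$ consist of the edges of $F$ incident to $V$. By parity, $F_V$ contains an odd number of edges to $\mathsf a$. The number of sets $F$ giving a specified pair $(V,F_V)$ is $2^{\mathrm{cyc}(\mathcal G-V)}$.

Condition on $V$, on $F_V$, and on the Poisson points in the cells of $V$. Every component of the union of their balls meets $O$, and some component meets $A$. Choose a curve $\Gamma$ from $O$ to $A$ in this union. The remaining points $\eta'$ have density proportional to $2^{\mathrm{cyc}(\mathcal G-V)-\mathrm{cyc}(\mathcal G)}$ with respect to the Poisson law.

A *port* is a pair $(v,Q)$, where $v\in V$ and $Q\notin V$ is a cell. A point of $Q$ *meets* this port if it creates the edge $\{v,Q\}$ of $\mathcal G$. Let $\Sigma$ be the set of ports. We have
$$\mathrm{cyc}(\mathcal G)-\mathrm{cyc}(\mathcal G-V)=\mathrm{cyc}(\mathcal G[V])+\#\{\text{edges leaving }V\}-\#\{\text{components of }\mathcal G-V\text{ adjacent to }V\}.$$
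The component of $\mathsf a$ is always adjacent to $V$. So the density is proportional to $2^b$, where $b$ counts the ports not met, together with the clusters of $\eta'$ that meet a port and whose balls miss $A$.

Approximate $\eta'$ by independent sites on a fine grid. Represent each site by a hyperedge containing the ports it meets, one node shared with each adjacent site, and a private node for each of $A,T$ that its ball meets. Then $b=b_A$.

A site meets boundedly many ports. It is adjacent to boundedly many clusters, because each cell is a clique. Thus Lemma 3.2 applies with an absolute $\Delta$. A connection from $T$ to a port implies $T\leftrightarrow O$. Letting the mesh tend to zero, the conditional probability of $\{O\not\leftrightarrow T\}$ is at most $\mathbb P(T\not\leftrightarrow\Sigma)^{1/K}$, with $\eta'$ now Poisson.

*Step 2: from ports to the curve.* If $T$ meets a cell of $V$, then $T\leftrightarrow O$. So assume it does not. Let $\mathcal N$ be the union of the cells within chain distance $C$ of the cells of $V$, with $C$ so large that $\mathcal N$ contains their $4$-neighborhood in $D$.

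Reveal the Poisson process in $D\setminus\mathcal N$. Let $\mathcal K$ be the set of its points that are connected to $T$ there, and let $E$ be the event that their balls miss $O$. Let $H$ consist of the points of $\mathcal N$ within distance $1$ of $\mathcal K$ or within distance $\frac12$ of $T$. Requiring $H$ to be empty gives
$$\mathbb P(O\cup\Gamma^+\not\leftrightarrow T)\ge\mathbb E[e^{-\lambda|H|};E].$$

At least a fixed fraction of the volume of $H$ lies outside the cells of $V$. Indeed, a cell of $V$ that meets $H$ is within distance $\frac12$ of a cell meeting $T$, and the latter cell is contained in $H$.

Take a cell $Q\subseteq\mathcal N$ outside $V$. With probability at least $c|H\cap Q|$, the set $H\cap Q$ is occupied, and so are the intermediate cells of a shortest chain from $Q$ to $V$. This event implies $T\leftrightarrow\Sigma$. The cells split into boundedly many classes, within each of which these events are independent. Hence
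$$\mathbb P(T\not\leftrightarrow\Sigma)\le\mathbb E[e^{-c|H|};E].$$
Jensen's inequality now gives (3.1). Inequality (3.2) follows from $1-(1-x)^a\ge ax$. ∎

### 3.2 The three-point inequality

**Proposition 3.3.** *Let $x\in D$, and let $A_1,A_2\subseteq D$ be compact. Put $p_i=\mathbb P(x\leftrightarrow A_i)$ and $p_{12}=\mathbb P(A_1\leftrightarrow A_2)$. Then*
$$\mathbb P(x\leftrightarrow A_1,\ x\leftrightarrow A_2)\le C\sqrt{p_1p_2p_{12}}.$$

*Proof.* As in [8], we explore depth first. Maintain a stack $x_0=x,x_1,\dots,x_k$. Sweep the unexamined part of $D\cap B(x_k,1)$, or of $D\cap B(x,\frac12)$ if $k=0$. If a Poisson point is found, stop the sweep and add that point to the stack. Otherwise remove $x_k$. The unexamined region always carries a fresh Poisson process.

Stop when the ball of the top point meets $A_1\cup A_2$, and let $E$ be the event that it meets $A_1$. Consider the martingale of conditional probabilities of $\{x\leftrightarrow A_2\}$, and let $M$ be its value at the stopping time. By symmetry, it suffices to bound $\mathbb E[M;E]$. We claim that
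$$\mathbb P(E,\ M>3u)\le Cp_2p_{12}/u^2\qquad(p_2\le u\le1).\tag{3.4}$$
Let $c_1$ be a lower bound for the probability that a cell is occupied. Define
$$H=\{y\in D:\mathbb P(B(y,\tfrac12)\leftrightarrow A_2)\ge c_1u\},\qquad \hat H=H+B_{1/2}.$$
The set $H$ contains every $y\in D$ whose ball meets $A_2$.

*Case 1: some $x_i$ with $i\ge1$ lies in $H$.* For every compact $O\subseteq D$,
$$\mathbb P(O\text{ meets }\hat H\text{ or }O\leftrightarrow\hat H)\le C\,\mathbb P(O\leftrightarrow A_2)/u.$$
If $O$ misses $\hat H$, this is (3.2). Otherwise, use FKG with the event that all cells near a meeting point are occupied. The two parts of the stack on either side of $x_i$ realize this event disjointly for $O=\{x\}$ and for $O=A_1$. By BK, this case contributes at most $Cp_2p_{12}/u^2$.

*Case 2: there is no such $x_i$.* Let $h_i$ be the conditional probability that unexamined points join $A_2$ to one of $x_0,\dots,x_i$. Then $h_0\le u$, the increments of $h_i$ are at most $u$, and $h_k=M>3u$. Choose $i$ with $u<h_i\le2u$.

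The martingale was at least $h_i$ when $x_i$ was added. So it had exceeded $u$ by then, and $x_{i+1},\dots,x_k$ lie in the region that was unexamined when it first did so. With conditional probability greater than $u$, the set $A_2$ is joined to one of these points by unexamined points. It is then joined to $A_1$ within that region.

The martingale exceeds $u$ with probability at most $p_2/u$. Hence $u$ times the contribution of this case is at most $(p_2/u)p_{12}$. This proves (3.4).

By FKG, $u_0=(p_2p_{12}/p_1)^{1/2}\ge p_2$. Integrating (3.4) gives $\mathbb E[M;E]\le3u_0p_1+Cp_2p_{12}/u_0$, as required. ∎

For a probability measure $\mu$ on $D$, put
$$I(\mu)=\iint\sqrt{\tau^D(x,x')}\,\mu(dx)\mu(dx').$$

**Corollary 3.4.** *Let $\mu$ be supported on $\gamma\cap D$, let $T\subseteq D$ be compact, and put $U(x)=\mathbb P(x\leftrightarrow T)$. Then*
$$\mathbb P(\gamma\leftrightarrow T)\ge c\min\Big\{1,\ \Big(\int\sqrt U\,d\mu\Big)^2\Big/I(\mu)\Big\}.$$

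*Proof.* The variable $Y=\int\mathbf 1_{\{x\leftrightarrow T\}}U(x)^{-1/2}\mu(dx)$ has mean $\int\sqrt U\,d\mu$. Use BK when $x,x'$ lie in different components, and Proposition 3.3 otherwise. This gives $\mathbb EY^2\le(\mathbb EY)^2+CI(\mu)$. Now apply Cauchy–Schwarz. ∎

## 4 Bounds from rotation invariance

**Lemma 4.1.** *If $x\mapsto\kappa(|x|)$ is continuous and positive definite on $\mathbb R^3$, then $\kappa(t)\le t^{-1}\int_0^t\kappa(w)\,dw$.*

*Proof.* By Bochner's theorem, $\kappa$ is a mixture of the functions $\sin(kt)/(kt)$. So it suffices to check that $\sin x\le\int_0^x y^{-1}\sin y\,dy$ for $x\ge0$. On $[0,\pi]$ this follows by differentiation. For $x\ge\pi$ the integral exceeds $1$. ∎

**Proposition 4.2.** *For $r\ge r_0$,*
$$\int_0^r\sqrt{\tau_{5r}(t)}\,dt\ \ge\ c\,(r\pi(r))^2\Big(\int_0^r\sqrt{\pi(t)/t}\,dt\Big)^{-2}.$$

*Proof.* We prove the statement with $4r$ in place of $r$. Let $D=B_{5r}$.

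*Step 1: an upper bound on $\pi$.* The function $U(x)=\int_D\tau^D(x,y)\,dy$ is radial and continuous. Let $o$ minimize it on $\{r\le|x|\le2r\}$, and let $A$ be the boundary sphere of this shell that is farther from $o$. Then
$$\mathbb P(o\leftrightarrow A\text{ in }D)\ge c\pi(4r).$$
For the outer sphere this is immediate. For the inner sphere, cover $\partial B(o,|o|)$ by boundedly many rotations of $B_r$ about $o$.

Let $\gamma$ be a curve from $o$ to $A$, and let $\mu$ be its radial measure in the shell between them. Set
$$Y_y=\int\mathbf 1_{\{x\leftrightarrow y\text{ in }D\}}U(x)^{-1}\mu(dx).$$
Then $\int_D\mathbb EY_y\,dy=1$. Proposition 3.3 and Cauchy–Schwarz in $y$ give
$$\int_D\mathbb EY_y^2\,dy\le C\iint\Big(\frac{\tau^D(x,x')}{U(x)U(x')}\Big)^{1/2}\mu(dx)\mu(dx')\le\frac{CI(\mu)}{U(o)}.$$
Hence $\int_D\mathbb P(\gamma\leftrightarrow y\text{ in }D)\,dy\ge cU(o)/I(\mu)$.

Apply (3.2) with $O=\{o\}$ and $T=\{y\}$, and integrate over $y$. This is allowed because the law of $\Gamma$ does not depend on $y$. The factor $U(o)$ cancels, leaving
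$$\pi(4r)\le C\sup_\mu I(\mu),\tag{4.1}$$
where the supremum is over these radial measures.

*Step 2: from pointwise values to averages.* For $k\ge0$, define
$$\kappa_k(|x|)=\frac1{|B_{10r}|}\int_{\{z:\ 0,x\in B(z,10r)\}}\mathbb P\big(0,x\text{ lie in one component of }Z(B(z,10r))\text{ of diameter}\ge k\big)\,dz.$$
This function is radial and continuous. It is positive definite, being an average of sums of kernels of the form $\mathbf 1_S(x)\mathbf 1_S(x')$.

Write $\kappa=\kappa_0$. Then $\kappa\le\tau_{20r}$, and $\tau^D(x,x')\le8\kappa(|x-x'|)$ for $x,x'\in B_{2r}$. For large $t$ and $w\le t$,
$$\kappa_t(w)\le C\pi(t/12)\sqrt{\kappa(w)}.$$
For $w\ge t/4$, this follows from (2.1). For $w<t/4$, apply Proposition 3.3 in $B(z,10r)$ with $A_2=\{y\in B(z,10r):|y|\ge(t-1)/2\}$, and then Jensen's inequality in $z$.

Put $J=\int_0^{4r}\sqrt\kappa$. Since $\kappa(t)=\kappa_t(t)$, Lemma 4.1 gives
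$$\kappa(t)\le CJ\,\pi(t/12)/t\qquad(0<t\le4r).$$
For bounded $t$ this holds simply because $J\ge c$. The right-hand side is decreasing in $t$. So (4.1) and (2.2) yield
$$r\pi(4r)\le C\sqrt J\int_0^{4r}\sqrt{\pi(t)/t}\,dt.\qquad∎$$

**Lemma 4.3 (Gluing at a point).** *Let $\ell\ge r_0$ and $2\ell\le R\le\infty$. Let $D\supseteq B(y,R)$ be a domain or $\mathbb R^3$, and let $O$ be compact with $\operatorname{dist}(O,y)\ge2\ell$. Then*
$$\mathbb P(O\leftrightarrow y\text{ in }D)\ge c\,\frac{\big(\int_\ell^{2\ell}\sqrt{\tau_R}\big)^2}{\ell\int_0^\ell\pi}\ \mathbb P(O\leftrightarrow B(y,\ell)\text{ in }D).$$

*Proof.* Use (3.2) with $A=B(y,\ell)$ and $T=\{y\}$. The curve $\Gamma$ crosses the shell $\{\ell\le|x-y|\le2\ell\}$. Apply Corollary 3.4 in $B(y,R)$ to its radial measure, and bound $I$ by (2.1) and (2.2). The displayed fraction is bounded, by (2.1), so the minimum with $1$ can be dropped. Infinite volume follows by monotone convergence. ∎

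## 5 Bootstrap analysis

The following proposition is proved in Section 7, using only Section 2.

**Proposition 5.1.** *There is $\Lambda_0$ with the following property. If $\Lambda\ge\Lambda_0$, $b\ge r_0$ and $R\ge b\,e^{(\log\Lambda)^3}$, then the bound*
$$\pi(s,t)\le\Lambda s/t\tag{5.1}$$
*cannot hold for all $b\le s\le t\le R$.*

**Proposition 5.2.** *There is $\varepsilon>0$ such that*
$$\pi(s)\le C(t/s)^{1-\varepsilon}\pi(t)\qquad(0<s\le t,\ t\ge1).\tag{5.2}$$

*Proof.* Fix a large integer $n$. Until the last paragraph, constants do not depend on $n$. Let $q_j=2^j\pi(2^j)$. Call $j\ge0$ a *record* if $q_i2^{-i/n}\le q_j2^{-j/n}$ for all $0\le i\le j$. Thus $0$ is a record. We claim that every record is followed by another within $n$ steps.

Suppose this fails at $j$, and write $r=2^j$ and $q=q_j$. Then
$$t\pi(t)\le Cq\,(t/r)^{1/n}\qquad(0<t\le2^nr).\tag{5.3}$$
For $t<1$ this uses $q\ge q_0r^{1/n}$. It follows that
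$$\int_0^{2^nr}\pi\le Cnq,\qquad \int_0^r\sqrt{\pi(t)/t}\,dt\le Cn\sqrt q.$$

If $r\ge r_0$, Proposition 4.2 gives $\int_0^r\sqrt\tau\ge cq/n^2$. By (2.1) and (5.3), the range $t\le2^{-n^2}r$ contributes at most $Cnq2^{-n}$. So some $\ell\le r$ satisfies
$$\int_\ell^{2\ell}\sqrt\tau\ge cq/n^4.\tag{5.4}$$
If $\ell<r_0$ or $r<r_0$, then $q\le Cn^4$, and (5.4) holds with $\ell=r_0$. We may thus assume $r_0\le\ell\le r_0r$.

The fraction in Lemma 4.3 at this scale is at least $cn^{-9}q/\ell$. Apply that lemma at both ends of the connection in Lemma 2.1. This gives
$$\tau(t)\ge cn^{-18}q^2/t^2\qquad(t\ge10\ell).$$
Now apply Lemma 4.3 at any scale $s\ge10\ell$, with $O=\partial B_t$ and $2s\le t\le2^nr$. We obtain
$$\pi(t)\ge cn^{-19}(q/s)\,\pi(s,t).$$
Together with (5.3), this gives (5.1) with $\Lambda=n^{20}$, $b=10r_0r$ and $R=2^nr$. For large $n$, this contradicts Proposition 5.1 and proves the claim.

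Fix such an $n$. Given $i\le j$, choose a record $j'\in[j,j+n]$. Since $q_{j'}\le2^nq_j$, we get $q_i2^{-i/n}\le2^nq_j2^{-j/n}$. This yields (5.2) with $\varepsilon=1/n$. ∎

## 6 Proof of the main theorems

### 6.1 Hyperscaling

By Proposition 4.2 and (5.2), $\int_0^r\sqrt{\tau_{5r}}\ge cr\pi(r)$. The range $t\le\delta r$ contributes at most $C\delta^\varepsilon r\pi(r)$. Fixing a small $\delta$, we find $\ell\in[\delta r,r]$ with $\int_\ell^{2\ell}\sqrt{\tau_{5r}}\ge cr\pi(r)$.

Put $s=\delta r$ and $K_0=5/\delta$. Lemma 4.3 gives
$$\mathbb P(O\leftrightarrow y\text{ in }D)\ge c\pi(s)\,\mathbb P(O\leftrightarrow B(y,s)\text{ in }D)\tag{6.1}$$
whenever $s\ge r_0$, $D\supseteq B(y,K_0s)$ and $\operatorname{dist}(O,y)\ge K_0s$.

Taking $O=\partial B_t$ gives $\pi(s,t)\le C\pi(t)/\pi(s)$. The cases $t<K_0s$ and $s<r_0$ follow from (5.2) and monotonicity. The reverse inequality follows from (2.1) and (5.2).

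Next apply (6.1) at both ends of the connection in Lemma 2.1, with $s=t/(10K_0)$. For all large $t$,
$$\tau_{2t}(t)\ge c\pi(t)^2.\tag{6.2}$$
With (2.1), this proves $\tau\asymp\pi^2$.

For the volume, Markov's inequality and (5.2) give
$$\mathbb P(|\mathscr C|\ge t^3\pi(t))\le\pi(t)+\frac{\int_{B_t}\tau(|x|)\,dx}{t^3\pi(t)}\le C\pi(t).$$
Conversely, let $Y=|\mathscr C\cap(B_{2r}\setminus B_r)|$. It vanishes unless $0\leftrightarrow\partial B_r$. We have $\mathbb EY\ge cr^3\pi(r)^2$, while Proposition 3.3 and (5.2) give $\mathbb EY^2\le Cr^6\pi(r)^3$. The Paley–Zygmund inequality, conditionally on $0\leftrightarrow\partial B_r$, gives $\mathbb P(Y\ge cr^3\pi(r))\ge c\pi(r)$. Taking $r$ to be a large multiple of $t$ completes the proof of (1.1).

### 6.2 Joining curves

From now on, $s$ exceeds a large absolute constant $r_1$.

**Lemma 6.1.** *Any two curves in $B_{10s}$ of diameter at least $s$ are connected in $B_{100s}$ with probability at least $c$.*

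*Proof.* Take $D=B_{100s}$. By (6.2), $\tau^D(x,y)\ge c\pi(s)^2$ for $x,y\in B_{10s}$. By (2.2) and (5.2), each curve carries a measure with $I(\mu)\le C\pi(s)$. Corollary 3.4 with $T=\{y\}$ shows that each $y\in B_{10s}$ is connected to the first curve with probability at least $c\pi(s)$. Apply the corollary again, to the second curve, with $T$ equal to the first. ∎

**Lemma 6.2.** *Let $\lambda\in[\lambda_c/2,\lambda_c]$. Let $D$ be a domain containing a curve $O$ of diameter at least $2s$ and compact sets $T_0,\dots,T_k$, with $T_0\cap O\ne\varnothing$ and $k\ge1$. Suppose that, for $i<k$ and $y\in T_i$, every curve from $y$ to $\partial B(y,s)$ is connected to $T_{i+1}$ in $D$ with probability at least $1-h$. Then*
$$\mathbb P(O\leftrightarrow T_k\text{ in }D)\ge(1-h^a)^k.$$

*Proof.* The hypothesis applied to a piece of $O$ gives the case $k=1$. For the inductive step, use (3.1) with $A=T_i$ and $T=T_{i+1}$. The set $O\cup\Gamma$ contains a curve of the required kind. ∎

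Take the $T_i$ to be balls of radius $s$, with centers spaced by at most $s$ along a curve whose $200s$-neighborhood lies in $D$. By Lemma 6.1, we may take $h=1-c$.

With $s=r/1000$ and $D$ a tube along the axis of $\mathcal R$, extended past the two faces, this proves the lower bound in Theorem 1.1. Bounded values of $r$ are trivial.

We can also chain along $\partial B_{2r}$, and take a piece of a second curve as the last target. This gives, for large $r$:
$$\text{two curves crossing }\{r\le|x|\le3r\}\text{ are connected in this shell with probability at least }c.\tag{6.3}$$

### 6.3 Crossing probabilities stay away from one

Define
$$g_\lambda(s)=\sup\mathbb P_\lambda\big(\gamma\not\leftrightarrow B(z,s)\text{ in }B_{100s}\big),$$
where the supremum is over $|z|\le10s$ and curves $\gamma\subseteq B_s$ from $0$ to $\partial B_s$.

**Lemma 6.3.** *There is $\varepsilon_0>0$ such that $g_{\lambda_c}(s)\ge\varepsilon_0$ for all $s\ge r_1$.*

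*Proof.* Let $m=\lceil2/a\rceil$, and let $L$ be large. Consider $\gamma$ and $z$ at scale $Ls$. Choose points $u_1,\dots,u_m\in\gamma\cap B_{Ls/2}$ at mutual distances at least $Ls/(2m)$.

Choose $w\in B(z,Ls/4)$ so that the segments $[u_i,u_i+w]$ are more than $400s$ apart. This excludes only directions within angle $Cm/L$ of some $\pm(u_i-u_j)$, so it is possible for a large absolute $L$.

Apply Lemma 6.2 with $h=g_\lambda(s)$ in the disjoint $200s$-neighborhoods of these segments. By independence,
$$g_\lambda(Ls)\le\big(11L\,g_\lambda(s)^a\big)^m\le C_1g_\lambda(s)^2.$$

Put $\varepsilon_0=1/(2C_1)$, and suppose $g_{\lambda_c}(s)<\varepsilon_0$. Since $g_\lambda(s)$ is Lipschitz in $\lambda$, the same holds for some $\lambda<\lambda_c$. Then $g_\lambda(L^ks)\to0$ as $k\to\infty$. This contradicts subcritical exponential decay. ∎

**Lemma 6.4.** *There are $L,\delta>0$ such that $\pi(t,11Lt)\le1-\delta$ for all $t>0$.*

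*Proof.* For bounded $t$, the set $Z$ misses $B_t$ with probability bounded below. Suppose the inequality fails for a large $t$, and put $s=Lt$. Fix $\gamma$ and $z$ as in the definition of $g_{\lambda_c}(s)$. All connections below are in $B_{100s}$.

The ball $B(z,s)$ contains a ball $O$ of radius $s/4$ whose center has norm in $[s/2,11s]$. A bounded number of rotations of $O$ cover the sphere about the origin through that center. By FKG and symmetry, $\mathbb P(O\not\leftrightarrow B_t)\le\delta^c$.

Every curve from $O$ to $B_t$ crosses the shells $\{4^it\le|x|\le3\cdot4^it\}$ contained in $B_{s/4}$, and so does $\gamma$. By (6.3) and independence, the two curves fail to be connected with probability at most $CL^{-c}$.

Inequality (3.1) with $A=B_t$ and $T=\gamma$ now gives $g_{\lambda_c}(s)\le\delta^c+CL^{-ca}$. For small $\delta$ and large $L$, this contradicts Lemma 6.3. ∎

*Proof of Theorem 1.1.* Cover one of the two faces by $C(\rho)$ balls of radius $t=r/(22L)$ centered on it. A crossing connects one of these balls to distance $11Lt$ from its center. By Lemma 6.4 and FKG, $\mathbb P(N=0)\ge\delta^{C(\rho)}$. Distinct components of $Z\cap\mathcal R$ use distinct balls, so BK gives the tail bound. The lower bound was proved in Section 6.2. ∎

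*Proof of Theorem 1.2.* Section 6.1 proves (1.1). The lower bound in (1.2) follows from (1.1) and (5.2). The upper bound follows from Lemma 6.4 and independence in separated annuli, after decreasing $\varepsilon$. ∎

## 7 Critical crossings are not straight

We now prove Proposition 5.1. Assume (5.1) for all $b\le s\le t\le R$. By *$k$ arms from $s$ to $t$* around $y$, we mean $k$ disjoint paths from $B(y,s)$ to the complement of $B(y,t)$. By BK,
$$\mathbb P(k\text{ arms from }s\text{ to }t)\le(\Lambda s/t)^k.\tag{7.1}$$

We count the places where crossings meet a horizontal plane. By (7.1), this count is at most $C\Lambda^2$ on average, at every resolution. We show that it nevertheless grows by a constant factor whenever the resolution is refined by a fixed power of $\Lambda$.

### 7.1 Counting squares

Restrict $\eta$ to the column $[-2R,2R]^2\times\mathbb R$, and call the third coordinate the height. A *crossing* is a path from height at most $0$ to height at least $R$. By Lemma 2.1, a crossing exists with probability at least $c$.

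For $s\in\{b,2b,4b,\dots\}$, tile all horizontal planes by the same nested grids of $s$-squares. A path *passes through* a square if one of its edges, viewed as a segment, does. A square is *used* if some crossing passes through it. Put
$$N(s)=\int_{R/3}^{2R/3}\mathbb E\,\#\{\text{used }s\text{-squares at height }m\}\,dm.$$
A used square has two arms from $2s$ to $R/5$. Hence
$$cR\le N(s)\le C\Lambda^2R\qquad(s\le R/100).\tag{7.2}$$

Let $M$ be the least power of two with $M\ge\Lambda^8$. We prove
$$N(s)\ge(1+c)N(M^5s)\qquad(M^5s\le R/100).\tag{7.3}$$
This can be iterated $c(\log\Lambda)^2$ times, which contradicts (7.2) for large $\Lambda$.

Fix $s$, and put $L_1=M^3s$, $L_2=M^4s$ and $L_3=M^5s$. A square means an $s$-square unless stated otherwise. A used square is *lonely* if it is the only used square in its $L_3$-square, and *crowded* otherwise. Split $N(s)=N_{\rm lo}+N_{\rm cr}$ accordingly.

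We have $N_{\rm cr}\le2(N(s)-N(L_3))$. In view of (7.2), inequality (7.3) therefore follows from
$$N_{\rm lo}\le CN_{\rm cr}+\tfrac12N(s)+CR/\Lambda.\tag{7.4}$$

### 7.2 Localization

Tile space by cubes $Q$ of side $L_1$, aligned with the grids. We consider those meeting the heights $[R/3,2R/3]$. Let $Q'$ and $Q^+$ be the concentric cubes of sides $2L_1$ and $3L_1$. Let $\partial$ be the set of Poisson points outside $Q^+$ that are within distance $1$ of it.

Let $G_Q$ be the event that two disjoint paths outside $Q^+$ join $\partial$ to height at most $0$ and to height at least $R$, respectively. This event is necessary for a crossing to visit $Q^+$. By (7.1),
$$L_1\sum_Q\mathbb P(G_Q)\le C\Lambda^2R.\tag{7.5}$$

Each $Q$ contains at most one lonely square per height. We may therefore discard two kinds of cubes.

- Cubes within distance $2L_2$ of a vertical wall of the $L_3$-grid contribute at most $C\Lambda^2R/M$ to $N_{\rm lo}$.
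- Cubes for which three disjoint paths outside $Q^+$ join $\partial$ to distance $L_2$ from the center contribute at most
$$CL_1(R/L_1)^3(\Lambda L_1/L_2)^3(\Lambda L_2/R)^2=C\Lambda^5R/M.$$

For a remaining cube, condition on the configuration outside $Q^+$, and assume $G_Q$. By Menger's theorem, two vertices $f,g$ separate $\partial$ from distance $L_2$ in the graph outside $Q^+$. Each of the two paths in $G_Q$ contains exactly one of them. Let $f$ be the higher one.

Let $W$ consist of $f$ and $g$, the Poisson points in $Q^+$, and the points outside $Q^+$ that can be reached from $\partial\setminus\{f,g\}$ by a path outside $Q^+$ avoiding $f,g$. The parts of the two paths beyond $f$ and $g$ avoid $W$. So every $f$–$g$ path in $W$ extends to a crossing. Conversely, every crossing that visits $Q^+$ does so along an $f$–$g$ path in $W$.

From now on we work in $W$, and only $\eta\cap Q^+$ is random. The set $W$ lies in a single column of the $L_3$-grid. Thus, if $f$–$g$ paths pass through two distinct squares at the same height, both squares are crowded.

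### 7.3 Creating a loop or a zigzag

Let $\mathcal T=\{2^is:M\le2^i<M^2\}$, and fix $t\in\mathcal T$. Call a square of $Q'$ *triple* if its center has three arms from $2s$ to $t/4$. Call it *long* if its center has two arms from $t/2$ to $L_1/4$. These events are independent and depend only on $\eta\cap Q^+$. Used squares are long. At any height,
$$\mathbb E\,\#\{\text{long triple squares of }Q'\}\le C(L_1/s)^2(\Lambda s/t)^3(\Lambda t/L_1)^2\le C\Lambda^5/M.\tag{7.6}$$

Fix a height $m$ in the range of $Q$, with $f$ above $m+t$ and $g$ below $m-t$. Let $\omega^+$ and $\omega^-$ be the configurations at heights in $(m,m+t)$ and $(m-t,m)$. Their components are the *upper* and *lower clusters*. A *band path* is a path with all heights in $[m-t/2,m+t/2]$. A cluster *touches* a square if it has a point within distance $1$ of it.

For an upper cluster $C$, let $E(C)$ be the event that a path above height $m+t/2$ joins $C$ to $f$. Its *value* is $\alpha(C)=\mathbb P(E(C)\mid\omega^+)$. Define $F(C)$ and $\beta(C)$ symmetrically for lower clusters and $g$. Given $\omega=(\omega^+,\omega^-)$, the events $E(\cdot)$ are independent of the events $F(\cdot)$.

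Let $\sigma$ be a square of $Q$ at height $m$. Let $\alpha_\sigma$ and $\beta_\sigma$ be the largest values of an upper and a lower cluster touching $\sigma$, or $0$ if there is none. For $u,v>0$, define three increasing events of $\omega$:

- $\mathcal A(u,v)$: a lower cluster of value at least $v$ is joined to an upper cluster of value at least $u$ by a band path that crosses height $m$ only through $\sigma$.
- $\mathcal X(u,v)$: a lower cluster of value at least $v$ that touches $\sigma$ is joined to an upper cluster of value at least $u$ by a band path that does not pass through $\sigma$.
- $\mathcal Y(u,v)$: an upper cluster of value at least $u$ that touches $\sigma$ is joined to a lower cluster of value at least $v$ by a band path that does not pass through $\sigma$.

Let $K$ be an absolute constant, chosen in Section 7.4. Call $\sigma$ *flexible* if it is not triple, $\alpha_\sigma\beta_\sigma>0$, and at $(u,v)=(\alpha_\sigma,\beta_\sigma)$ the event $\mathcal A(u,v)$ holds and
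$$\mathbb P(\mathcal X(u,v)\mid\omega^-)\ge\frac1{2K},\qquad \mathbb P(\mathcal Y(u,v)\mid\omega^+)\ge\frac1{2K}.$$

**Lemma 7.1.** $\ \mathbb E[\alpha_\sigma\beta_\sigma;\ \sigma\text{ flexible}]\le16K^2\,\mathbb P(\sigma\text{ crowded})+4K^2\,\mathbb E[\alpha_\sigma\beta_\sigma;\ \sigma\text{ triple}].$

*Proof.* Apply FKG first in $\omega^+$ and then in $\omega^-$. For fixed $u,v$, this gives
$$\mathbb P(\mathcal A\cap\mathcal X\cap\mathcal Y)\ge\mathbb E\big[\mathbf 1_{\mathcal A}\,\mathbb P(\mathcal X\mid\omega^-)\,\mathbb P(\mathcal Y\mid\omega^+)\big].$$
Integrate over $u,v>0$. The right-hand side becomes at least $(2K)^{-2}\mathbb E[\alpha_\sigma\beta_\sigma;\ \sigma\text{ flexible}]$. On the left, triple configurations contribute at most $\mathbb E[\alpha_\sigma\beta_\sigma;\ \sigma\text{ triple}]$.

Suppose $\sigma$ is not triple and $\alpha_\sigma\beta_\sigma>0$. Then exactly one upper cluster $C^+$ and one lower cluster $C^-$ of positive value touch $\sigma$. The pairs $(u,v)$ for which all three events hold therefore form a rectangle with a corner at the origin. It remains to show that
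$$\mathbb P(\sigma\text{ crowded}\mid\omega)\ge uv/4\qquad\text{on }\mathcal A\cap\mathcal X\cap\mathcal Y.\tag{7.7}$$

Let $C_1^+$ be the upper cluster supplied by $\mathcal X$, and $C_1^-$ the lower cluster supplied by $\mathcal Y$. Let $H$ be the graph formed by $C^\pm$, $C_1^\pm$ and the three band paths. Let $H'$ be $H$ with the edges through $\sigma$ removed.

*Case (a): $C^-$ and $C^+$ are connected in $H'$.* On $E(C^+)\cap F(C^-)$, one $f$–$g$ path crosses height $m$ only through $\sigma$, and another avoids $\sigma$. So $\sigma$ is crowded. This event has conditional probability at least $uv$.

*Case (b): $\mathbb P(E(C^+)\cap E(C_1^+)\mid\omega)\ge u/2$.* On $E(C^+)\cap E(C_1^+)\cap F(C^-)$ there are again two such paths. This event has conditional probability at least $uv/2$. The case $\mathbb P(F(C^-)\cap F(C_1^-)\mid\omega)\ge v/2$ is symmetric.

*Case (c): none of the above.* The event
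$$\big(E(C_1^+)\setminus E(C^+)\big)\cap\big(F(C_1^-)\setminus F(C^-)\big)$$
has conditional probability at least $uv/4$. On it, $C_1^+\ne C^+$. Add to $H$ the paths from $f$ to $C_1^+$ and from $g$ to $C_1^-$. They lie outside the band and avoid $C^\pm$, so they meet $H$ only in $C_1^+$ and $C_1^-$.

In the resulting graph, $f$ and $g$ are connected, but not without the edges through $\sigma$. So some $f$–$g$ path in this graph passes through $\sigma$. Its first crossing of height $m$ starts in $C_1^+$, which does not touch $\sigma$. Hence it also passes through another square. This proves (7.7). ∎

We need one more error bound. Let $\mathcal Z$ be the event that $\sigma$ has two arms from $2s$ to $t/4$, and put
$$z_\sigma=\mathbb P(\mathcal Z\mid\omega^-)+\mathbb P(\mathcal Z\mid\omega^+).$$
We have $\alpha_\sigma\beta_\sigma\le\mathbb P(\sigma\text{ long}\mid\omega)$. Also, $\alpha_\sigma>0$ forces an arm from $2s$ to $t/4$ in $\omega^+$, and this arm is independent of $\mathbb P(\mathcal Z\mid\omega^-)$. The same holds with the signs exchanged. The computation in (7.6) therefore gives
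$$\sum_\sigma\mathbb E\big[\alpha_\sigma\beta_\sigma(\mathbf 1_{\{\sigma\text{ triple}\}}+z_\sigma)\big]\le C\Lambda^5/M.\tag{7.8}$$

### 7.4 Most lonely squares are flexible

Fix a square $\sigma'$ of $Q'$ at height $h$. For $t\in\mathcal T$, use the definitions above with $m=h+t$. Let $V_t$ be the largest value of an upper cluster joined by a band path to a lower cluster touching $\sigma'$. Set $V_t=0$ if there is none.

Call $t$ *exceptional* for $\sigma'$ if resampling $\omega^+$ produces a value at least as large as the observed $V_t$ with probability at most $1/K$. This event is determined by the configuration below height $h+2t$. Given the configuration below height $h+t$, it has probability at most $1/K$.

Let $k=|\mathcal T|=\log_2M$, and fix $K=2^{1100}$. Successive conditioning shows that more than $k/100$ scales are exceptional with probability at most $2^kK^{-k/100}=M^{-10}$. There are $4M^6$ squares of $Q'$ at height $h$. Hence
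$$\mathbb P(\text{some square of }Q'\text{ at height }h\text{ has more than }k/100\text{ exceptional scales})\le4M^{-4}.\tag{7.9}$$
We make the symmetric definition looking downwards, towards $g$.

Call $(m,t)$ *bad* if one of the following occurs.

- (B1) Some square of $Q'$ at height $m$ or $m\pm t$ is long and triple.
- (B2) Some path with heights in $[m-t,m+t]$ starts within distance $1$ of $Q$ and has diameter at least $L_1/3$.
- (B3) Some square of $Q'$ at height $m\pm t$ is crowded.

A path as in (B2) visits at least $cL_1/t$ cubes of side $t$ in $Q'$ that have two arms from $2t$ to $L_1/20$. By (7.1), the expected number of such cubes in this slab is at most $C\Lambda^2$. Together with (7.6), this gives
$$\mathbb P(\text{B1 or B2})\le C\Lambda^5/M.\tag{7.10}$$

**Lemma 7.2.** *Let $m$ differ from the heights of $f$ and $g$ by more than $M^2s$. Suppose $\sigma\subseteq Q$ is lonely at height $m$, and $(m,t)$ is not bad. Then:*

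1. *$f$ is above $m+t$ and $g$ is below $m-t$.*
2. *$Q'$ contains lonely squares $\sigma^\pm$ at heights $m\pm t$.*
3. *The events $E(C^+)$ and $F(C^-)$ occur for an upper cluster $C^+$ and a lower cluster $C^-$ touching $\sigma$.*
4. *If $t$ is exceptional neither for $\sigma^-$ (upwards) nor for $\sigma^+$ (downwards), then $\sigma$ is flexible or $z_\sigma\ge1/(2K)$.*

*Proof.* Take an $f$–$g$ path through $\sigma$. Since $\sigma$ is lonely, all its crossings of height $m$ pass through $\sigma$.

Suppose both $f$ and $g$ lie above $m+t$. Consider the last crossing of height $m+t$ before the first visit to $\sigma$, and the first one after the last visit. Both lie in $Q'$, since (B2) fails. If they use different squares, these are crowded. If they use the same square, it is triple. Both are excluded. The case where $f$ and $g$ lie below $m-t$ is symmetric. This proves (1).

Orient the path from $g$ to $f$. Let $C^-$ contain the vertex just before its first crossing of height $m$, and let $C^+$ contain the vertex just after its last one. The part between these vertices is a band path, since otherwise $\sigma$ would be triple.

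The path then stays in $C^+$ until it first crosses height $m+t$, through a square $\sigma^+$. Since (B2) and (B3) fail, $\sigma^+$ lies in $Q'$ and is lonely. All crossings of that height therefore use $\sigma^+$. A later descent to height $m+t/2$ would make $\sigma^+$ triple. So $E(C^+)$ occurs. The same argument gives $\sigma^-$ and $F(C^-)$. This proves (2) and (3).

Almost surely, $C^\pm$ have positive values. As $\sigma$ is not triple, these values are $\alpha_\sigma$ and $\beta_\sigma$. Thus $\mathcal A(\alpha_\sigma,\beta_\sigma)$ holds.

For (4), note that $V_t\ge\alpha_\sigma$ for the square $\sigma^-$. Since $\sigma^-$ is not triple, $C^-$ is the only lower cluster that touches $\sigma^-$ and reaches the band. So after resampling $\omega^+$, with probability at least $1/K$ a band path joins $C^-$ to an upper cluster of value at least $\alpha_\sigma$.

Start this band path at its last vertex in $C^-$. If it does not pass through $\sigma$, then $\mathcal X(\alpha_\sigma,\beta_\sigma)$ holds in the resampled configuration. Otherwise, together with the upper cluster it reaches, it provides an arm from $\sigma$ disjoint from $C^-$. Then $\mathcal Z$ holds. Consequently,
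$$\mathbb P(\mathcal X(u,v)\mid\omega^-)\ge1/K-z_\sigma\qquad\text{at }(u,v)=(\alpha_\sigma,\beta_\sigma).$$
The bound for $\mathcal Y$ is symmetric. ∎

### 7.5 Completion of the proof

Heights within $M^2s$ of $f$ or $g$ have total length at most $4L_1/M$, and we discard them. Fix one of the other heights $m$ in the range of $Q$.

For a square that is not triple, the event in Lemma 7.2(3) has conditional probability $\alpha_\sigma\beta_\sigma$ given $\omega$. Combining Lemmas 7.1 and 7.2 with (7.8) and (7.10), we obtain, for each $t\in\mathcal T$,
$$\begin{aligned}\mathbb P(Q\text{ has a lonely square at height }m)\le{}&C\,\mathbb E\,\#\{\text{crowded squares of }Q'\text{ at heights }m,\ m\pm t\}+C\Lambda^5/M\\&+\sum_\pm\mathbb P(Q'\text{ has a lonely square at height }m\pm t\text{ for which }t\text{ is exceptional}).\end{aligned}$$

Integrate over $m$ and average over $t\in\mathcal T$. After shifting the height variable, (7.9) bounds each of the last two terms by
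$$\frac1{100}\int\mathbb P(Q'\text{ has a lonely square at height }h)\,dh+CL_1M^{-4}.$$

Now average over the configuration outside $Q^+$ and sum over $Q$. At almost every height, each square lies in at most eight of the cubes $Q'$. By (7.5), the error terms and the discarded heights total at most $C\Lambda^7R/M$. Heights of the cubes $Q'$ outside $[R/3,2R/3]$ add at most $C\Lambda^2L_1$. Including the cubes discarded in Section 7.2, we arrive at
$$N_{\rm lo}\le CN_{\rm cr}+\tfrac{16}{100}N(s)+C\Lambda^7R/M.$$
Since $M\ge\Lambda^8$, this is (7.4). Proposition 5.1 follows. ∎
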